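\documentclass[11pt]{article}
\usepackage{hyperref}
\usepackage{times}
\usepackage{mathpazo}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\minrk}{\mathrm{minrk}}
\newcommand{\agr}{\mathrm{agr}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\ip}[2]{\langle #1,#2 \rangle}

\begin{document}

\title{{\bf Minrank Is Hard to Approximate to within a Polynomial Factor}}
\author{Claude}
\date{Autonomous unpublished manuscript}
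\maketitle

\begin{abstract}
The {\em minrank} of a graph over a field is the least rank of a matrix with nonzero diagonal entries and with zeros in the positions of the non-edges. Over the binary field it equals the length of an optimal linear index code. Approximating it to within any constant factor is known to be $\mathsf{NP}$-hard, while the known algorithms achieve only nearly linear factors.

We show that unless $\mathsf{NP}=\mathsf{ZPP}$, the minrank of $n$-vertex undirected graphs cannot be efficiently approximated to within a factor of $n^c$, for some constant $c>0$. This holds over every field of positive characteristic, and it implies the same for linear index coding and for low-rank matrix completion over such fields. Over the reals we rule out the factor $2^{(\log n)^{1-\epsilon}}$, under a quasi-polynomial time assumption. The proof constructs random graphs for which every short linear index code splits into separate tasks, and those tasks spell out a sparse solution of a given linear system.
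\end{abstract}

\section{Introduction}

In {\em index coding}~\cite{BK98}, a server stores $n$ bits, each of which is wanted by one of $n$ clients. The clients are the vertices of a graph $G$, and each of them already holds the bits wanted by its neighbors. The server looks for a short message from which all the clients can compute their bits. Bar-Yossef, Birk, Jayram, and Kol~\cite{BBJK11} proved that the shortest such message that is linear over $\F_2$ has length $\minrk_{\F_2}(G)$. Here $\minrk_\F(G)$, the {\em minrank} of $G$ over a field $\F$, is the parameter that Haemers~\cite{Haemers79} had introduced to bound the Shannon capacity (see Definition~\ref{def:minrank}).

It is a basic question how well this parameter can be approximated in polynomial time. Peeters~\cite{Peeters96} showed that computing it exactly is $\mathsf{NP}$-hard. Langberg and Sprintson~\cite{LS11} ruled out all constant factors under a variant of the Unique Games Conjecture, and Chawin and Haviv~\cite{CH23} proved that all constant factors are $\mathsf{NP}$-hard over every finite field. To the best of our knowledge, no larger factor has been shown to be $\mathsf{NP}$-hard. On the other side, no algorithm with ratio $n^{1-\epsilon}$ is known.

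The minrank lies between the independence number and the clique cover number, and both of these are hard to approximate to within $n^{1-\epsilon}$ (see~\cite{FK98}). This does not carry over to the minrank, because linear algebra can do far better than covering by cliques: the minrank can be logarithmic in the clique cover number, and the ratio between the two can be nearly linear in $n$ (see~\cite{Peeters96,CH24}). The earlier hardness proofs derive their lower bounds on the minrank from lower bounds on chromatic numbers, and they lose a logarithm in doing so. A polynomial factor calls for a reduction that deals with low-rank matrices directly.

\subsection{Our Contribution}

We say that an algorithm approximates the minrank to within a factor $\rho$ if its output always lies between $\minrk_\F(G)$ and $\rho \cdot \minrk_\F(G)$. All graphs in this paper are undirected. Our main result is the following.

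\begin{theorem}\label{thm:main}
For every prime $p$ there is a constant $c>0$ such that the following holds for every field $\F$ of characteristic $p$. Unless $\mathsf{NP}=\mathsf{ZPP}$, no polynomial-time algorithm approximates the minrank over $\F$ of $n$-vertex graphs to within a factor of $n^c$.
\end{theorem}

In characteristic zero we obtain an almost polynomial factor.

\begin{theorem}\label{thm:zero}
Let $\F$ be a field of characteristic zero and let $\epsilon>0$. Unless $\mathsf{3SAT}$ has a randomized quasi-polynomial time algorithm, no polynomial-time algorithm approximates the minrank over $\F$ of $n$-vertex graphs to within a factor of $2^{(\log n)^{1-\epsilon}}$.
\end{theorem}

Minrank is a special case of low-rank matrix completion, so both theorems apply to that problem too. Section~\ref{sec:consequences} gives further consequences, for embedded index coding and for the orthogonality dimension.

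The theorems follow from one reduction, which does not depend on the field. A {\em check system} on $N \geq 4$ variables is a family $\calA$ of nonempty subsets of $[N]=\{1,\ldots,N\}$, each of size at most $3$. A {\em solution} of $\calA$ over $\F$ is a vector $x \in \F^N$ such that
\[ \sum_{i \in A} x_i = 0 \mbox{~~for all } A \in \calA, \qquad \mbox{and} \qquad \sum_{i=1}^N x_i \neq 0. \]
The {\em weight} $\wt(x)$ is the number of nonzero entries of $x$. The reduction preserves the minimum weight of a solution up to a known scaling and a constant factor.

\begin{theorem}\label{thm:reduction}
There is a randomized polynomial-time algorithm that maps a check system $\calA$ on $N$ variables to a graph $G$ with the following properties, where $\lambda = 10^4 N^5$, $\F$ is any field, and $k$ is any positive integer.
\begin{enumerate}
  \item\label{itm:yes} If $\calA$ has a solution over $\F$ of weight at most $k$, then always $\minrk_\F(G) \leq \lambda k$.
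  \item\label{itm:no} If $k \leq N$ and $\calA$ has no solution over $\F$ of weight smaller than $k$, then with probability at least $1/2$ we have $\minrk_\F(G) > \lambda k/100$.
\end{enumerate}
\end{theorem}

The plan of the proof resembles that of Haviv's lower bound for task-based embedded index coding~\cite{Haviv19}. There, the length of a code is a sum of minranks, one for each sender. Working with the pairs of vectors of Peeters~\cite{Peeters96}, Haviv bounds this sum by a product. An argument on orthogonal complements shows that many senders are needed, and each of them is expensive because its task contains a large biorthogonal system.

We arrange that the number of tasks needed is the optimum of an $\mathsf{NP}$-hard problem. The vertices of $G$ are random points of $[\lambda]^N$, and task $i$ is to broadcast, for each $c \in [\lambda]$, the sum of the messages whose $i$th coordinate is $c$. The edges are chosen so that the tasks in the support of any solution suffice for decoding. In~\cite{Haviv19} the splitting into tasks is imposed by the model. Here the code is unrestricted, and the main step is to prove that it splits anyway (Claim~\ref{claim:split}). Biorthogonal systems then show that each task costs about $\lambda$ dimensions (Claim~\ref{claim:cost}). We use random sampling, whereas~\cite{Haviv19} uses a spectral argument.

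\subsection{Related Work}

Approximation algorithms for index coding were given by Chlamt\'a\v{c} and Haviv~\cite{ChH14} for graphs of constant minrank, and by Blasiak, Kleinberg, and Lubetzky~\cite{BKL13} for the broadcast rate. Hardness of low-rank matrix completion over the reals was studied in~\cite{HMRW14,CH25}. Those works also treat approximate and positive semidefinite completions, which we do not consider.

Finding sparse solutions of linear systems, which over finite fields is the nearest codeword problem, is hard to approximate to within almost polynomial factors~\cite{ABSS97,DKRS03}. A polynomial factor for the binary field was recently obtained by OpenAI~\cite{OpenAI26}. We need this result in every positive characteristic, so we include a proof (Proposition~\ref{prop:sparse}). That proof follows the construction of~\cite{OpenAI26}, and we claim no novelty for it.

Several other ideas that we use have earlier sources. Attaching to each variable a random object, which is paid for only if the variable is used, is suggested by Hirahara's hardness proof for learning programs~\cite{Hirahara22}. Union bounds over low-rank configurations were used to bound the minrank of random graphs in~\cite{GRW18}, and over arbitrary fields, by means of zero-patterns, in~\cite{ABGMM20}. Passing from a small sample to the whole graph is a standard step in property testing~\cite{GGR98}. Finally, the random perturbation in Claim~\ref{claim:split} resembles the pinning technique for ranks of sparse matrices~\cite{CEGHR20}.

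\subsection{Outline}

Section~\ref{sec:prelim} contains the definitions and the two external results that we use. In Section~\ref{sec:proofs} we prove Theorem~\ref{thm:reduction}, derive Theorems~\ref{thm:main} and~\ref{thm:zero} from it, and list some consequences. Section~\ref{sec:remarks} describes what remains open.

\section{Preliminaries}\label{sec:prelim}

For $u,v \in \F^r$ we write $\ip{u}{v}=\sum_i u_iv_i$. Over every field, a subspace $V \subseteq \F^r$ satisfies $\dim V^\perp = r-\dim V$ and $(V^\perp)^\perp=V$. For subspaces $K,V \subseteq \F^r$, let
\[\rk(K,V)=\dim K-\dim(K \cap V^\perp).\]
This is the dimension of the space of functionals $\ip{\cdot}{v}$, $v \in V$, restricted to $K$.

\paragraph{Minrank.}
We work with the formulation of Peeters~\cite{Peeters96}.

\begin{definition}\label{def:minrank}
An $r$-dimensional {\em representation} of a graph $G$ over $\F$ assigns to each vertex $a$ a pair $(u_a,v_a) \in \F^r \times \F^r$ with $\ip{u_a}{v_a} \neq 0$, so that $\ip{u_a}{v_b}=0$ whenever $a$ and $b$ are distinct and non-adjacent. The least such $r$ is $\minrk_\F(G)$.
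\end{definition}

\noindent
Equivalently, $\minrk_\F(G)$ is the least rank of a matrix with ones on the diagonal and zeros in the positions of the non-edges.

\paragraph{Zero-patterns.}
The zero-pattern of a sequence of polynomials at a point is the set of indices of the polynomials that vanish there.

\begin{theorem}[\cite{RBG01}]\label{thm:RBG}
Over any field, a sequence of $S$ polynomials of degree at most $d$ in $e$ variables has at most $\binom{Sd+e}{e} \leq (Sd+1)^e$ zero-patterns.
\end{theorem}

\paragraph{Label cover.}
A label cover instance consists of a bipartite graph with sides $U$ and $U'$, label sets $\Sigma$ and $\Sigma'$ for the two sides, and a map $\pi_e : \Sigma \to \Sigma'$ for every edge $e$. A labeling satisfies the edge $e=(u,u')$ if $\pi_e$ maps the label of $u$ to the label of $u'$. The following consequence of the PCP theorem and of parallel repetition is used only for Theorem~\ref{thm:zero}.

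\begin{theorem}[\cite{ALMSS98,Raz98}; see~\cite{Feige98}]\label{thm:LC}
There is a constant $\gamma>0$ such that, given a 3CNF formula $\varphi$ and an integer $t \geq 1$, one can construct in time $|\varphi|^{O(t)}$ a label cover instance with the following properties. We have $|U'| \leq |U|$, and all vertices of $U$ have the same positive degree. If $\varphi$ is satisfiable then some labeling satisfies all the edges. Otherwise, no labeling satisfies more than a $2^{-\gamma t}$ fraction of them.
\end{theorem}

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:reduction}}

\paragraph{The graph.}
Let $\calA$ be a check system on $N$ variables, and set
\[ \ell = 100N^4, \qquad \lambda = 100N\ell, \qquad m=(\lambda N)^4, \qquad n=m^4, \qquad \Omega=[\lambda]^N. \]
For $y,z \in \Omega$, let $\agr(y,z)=\{i \in [N] \mid y_i=z_i\}$, and let
\[ \Gamma(z)=\big\{y \in \Omega ~\big|~ \agr(y,z) \in \calA \cup \{\emptyset\} \big\}. \]
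The algorithm draws $z^1,\ldots,z^n \in \Omega$ uniformly and independently. It outputs the graph $G$ on $[n]$ in which distinct vertices $a,b$ are adjacent if and only if $z^b \notin \Gamma(z^a)$. This relation is symmetric.

\begin{claim}\label{claim:yes}
If $x$ is a solution of $\calA$ over $\F$, then $\minrk_\F(G) \leq \lambda \cdot \wt(x)$.
\end{claim}

\begin{proof}
Use coordinates indexed by the pairs $(i,c)$ with $x_i \neq 0$ and $c \in [\lambda]$. In the coordinates $(i,z^a_i)$, let $v_a$ have the entry $1$ and let $u_a$ have the entry $x_i$. All their other entries are zero. Then $\ip{u_a}{v_b}=\sum_{i \in \agr(z^a,z^b)}x_i$. This is nonzero for $a=b$, and it is zero for distinct non-adjacent $a$ and $b$.
\end{proof}

The claim gives Item~\ref{itm:yes}. For the rest of this subsection, fix a field $\F$ and an integer $1 \leq k \leq N$ such that $\calA$ has no solution over $\F$ of weight smaller than $k$. Put
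\[ r = \lambda k/100, \qquad \mbox{so that} \qquad r \leq \lambda N/100 = N^2\ell. \]
We will show that an assignment of vectors of $\F^r$ to $m$ points can rarely be extended to a fresh random point. In contrast, a representation of $G$ would supply such extensions for almost all the vertices.

\paragraph{Sketches and boxes.}
A {\em sketch} is a list of $m$ pairs $(y^j,v_j) \in \Omega \times \F^r$. Given a sketch and a set $B \subseteq \Omega$, we write
\[ V(B)=\mathrm{span}\{v_j \mid y^j \in B\}. \]
A {\em box} is a set $T=T_1 \times \cdots \times T_N \subseteq \Omega$. A {\em random box} is chosen as follows, independently for each $i$: pick $t_i \in \{0,\ldots,\ell-1\}$ uniformly, and let $T_i$ be a uniformly random subset of $[\lambda]$ of size $\lambda-t_i$. In particular, $|T_i| \geq \lambda/2$.

Call a set $A \subseteq [N]$ {\em small} if $1 \leq |A| \leq 3$. There are at most $N^3$ small sets. For a small set $A$ and $z \in \Omega$, define
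\[ Q_A(z)=\{y \in \Omega \mid \agr(y,z) \supseteq A\}, \qquad Q'_A(z)=\{y \in \Omega \mid \agr(y,z) = A\}, \]
and let
\[ W(T,z)=\bigcap_{A \text{ small}} V(T \cap Q_A(z)). \]

\begin{definition}
A point $z \in \Omega$ is {\em extendable}, with respect to a sketch and a box $T$, if $z \in T$ and $W(T,z) \not\subseteq V(\Gamma(z))$.
\end{definition}

\begin{lemma}\label{lemma:core}
Fix any sketch. Let $T$ be a random box and let $z$ be a uniformly random point of $T$. Then $z$ is extendable with probability at most $0.1$.
\end{lemma}

We prove the lemma through three claims, in which the sketch is fixed and $T,z$ are as in the lemma. For $i \in [N]$ and $c \in T_i$, define
\[ K_0=V(T)^\perp, \qquad K_{i,c}=V(\{y \in T \mid y_i \neq c\})^\perp, \qquad K(z)=V\Big(\prod_{i}(T_i \setminus \{z_i\})\Big)^\perp. \]
Then $K_0 \subseteq K_{i,z_i} \subseteq K(z)$. Let $\delta_{i,c}=\dim K_{i,c}-\dim K_0$.

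For fixed $T$ and $i$, the spaces $K_{i,c}/K_0$, $c \in T_i$, are linearly independent. Indeed, suppose that $\sum_c u_c \in K_0$ with $u_c \in K_{i,c}$. If $y^j \in T$ and $y^j_i=c$, then $v_j$ is orthogonal to this sum and to every $u_{c'}$ with $c' \neq c$, hence also to $u_c$. Thus $u_c \in K_0$. It follows that $\sum_c \delta_{i,c} \leq r$, and so
\begin{equation}\label{eq:delta}
\E[\delta_{i,z_i}] \leq 2r/\lambda.
\end{equation}

For a small set $A$, let $K_A=\sum_{i \in A}K_{i,z_i}$, and let
\[ \rho_A=\rk\big(K_A,V(T \cap Q_A(z))\big), \qquad \rho'_A=\rk\big(K_A,V(T \cap Q'_A(z))\big). \]
We have $\rho'_A \leq \rho_A \leq \sum_{i \in A}\delta_{i,z_i}$, where the second inequality holds because $K_0$ is orthogonal to $V(T)$. A vector of $K_{i,z_i}$ is orthogonal to $V(T \cap Q_{\{i\}}(z))$ exactly when it lies in $K_0$, so $\rho_{\{i\}}=\delta_{i,z_i}$.

\begin{claim}\label{claim:stable}
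For every small set $A$, we have $\E[\rho_A-\rho'_A] \leq 0.01/N^3$.
\end{claim}

\begin{proof}
Condition on $T$ and on the coordinates of $z$ in $A$. This determines $K_A$, $Q_A(z)$, and $\rho_A$. Choose $\rho_A$ indices $j$ with $y^j \in T \cap Q_A(z)$ whose functionals $\ip{\cdot}{v_j}$ are linearly independent on $K_A$. A chosen point $y^j$ lies outside $Q'_A(z)$ only if it agrees with $z$ in a coordinate outside $A$, and this has probability at most $2N/\lambda$. The remaining chosen points number at most $\rho'_A$. By~\eqref{eq:delta},
\[ \E[\rho_A-\rho'_A] \leq \frac{2N}{\lambda} \cdot \E[\rho_A] \leq \frac{12Nr}{\lambda^2} \leq \frac{12N}{10^4 \ell} \leq \frac{0.01}{N^3}. \qedhere \]
\end{proof}

The next claim splits a decoding vector into one part for each coordinate.

\begin{claim}\label{claim:split}
With probability at least $0.98$, we have $K(z)=\sum_{i=1}^N K_{i,z_i}$.
\end{claim}

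\begin{proof}
Let $\Delta=\dim K(z)-\dim K_0$. We first compare $\E[\Delta]$ with $\sum_i \E[\delta_{i,z_i}]$.

For $s \in \{0,\ldots,\ell\}^N$, let $F(s)$ be the expected dimension of $V(S_1 \times \cdots \times S_N)$, where the $S_i$ are independent uniformly random subsets of $[\lambda]$ of sizes $\lambda-s_i$. The function $F$ takes values in $[0,r]$ and is non-increasing in each coordinate. Let $e_i$ be the $i$th unit vector and put $D_i(s)=F(s)-F(s+e_i)$. Given $t=(t_1,\ldots,t_N)$, the sets $T_i \setminus \{z_i\}$ are independent uniformly random subsets of sizes $\lambda-t_i-1$. Therefore
\[ \E[\delta_{i,z_i}]=\E[D_i(t)], \qquad \E[\Delta]=\E[F(t)-F(t+e_1+\cdots+e_N)]=\sum_{i=1}^N \E[D_i(t+e_1+\cdots+e_{i-1})]. \]
Fix all arguments of $D_i$ except the $i$th, and average over $t_i$. The sum telescopes, so the average lies in $[0,r/\ell]$. Adding $e_1+\cdots+e_{i-1}$ to $t$ changes the distribution of the other arguments by at most $N/\ell$ in total variation distance. Hence the $i$th term in $\E[\Delta]$ exceeds $\E[D_i(t)]$ by at most $Nr/\ell^2$, and
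\begin{equation}\label{eq:telescope}
\E[\Delta]-\sum_{i=1}^N \E[\delta_{i,z_i}] \leq \frac{N^2r}{\ell^2} \leq \frac{N^4}{\ell}=0.01.
\end{equation}

Next, let $J_i=\{j \mid y^j \in T \cap Q'_{\{i\}}(z)\}$. These sets are pairwise disjoint. Consider the linear map that sends $u \in \F^r$ to $(\ip{u}{v_j})_{j \in J_1 \cup \cdots \cup J_N}$. It vanishes on $K_0$, and it maps $K_{i,z_i}$ onto a space of dimension $\rho'_{\{i\}}$ that is supported on $J_i$. Thus
\[ \sum_{i=1}^N \rho'_{\{i\}} \leq \dim \Big(\sum_{i=1}^N K_{i,z_i}\Big)-\dim K_0 \leq \Delta. \]
So $\Delta-\sum_i \rho'_{\{i\}}$ is a non-negative integer, and it is positive whenever $K(z) \neq \sum_i K_{i,z_i}$. By~\eqref{eq:telescope}, Claim~\ref{claim:stable}, and $\rho_{\{i\}}=\delta_{i,z_i}$, its expectation is at most $0.02$. Markov's inequality completes the proof.
\end{proof}

Say that a coordinate $i$ is {\em used} if $K_{i,z_i}$ is not orthogonal to $W(T,z)$.

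\begin{claim}\label{claim:cost}
With probability at least $0.97$, fewer than $k$ coordinates are used.
\end{claim}

\begin{proof}
Condition on $T$. Put $V_{i,c}=V(\{y \in T \mid y_i=c\})$, and define $W_0=\F^r$ and $W_i=W_{i-1} \cap V_{i,z_i}$. Then $W(T,z) \subseteq W_i$ for all $i$.

Call a value $c \in T_i$ {\em active} for $i$ if $K_{i,c}$ is not orthogonal to $W_{i-1} \cap V_{i,c}$, and let $a_i$ be the number of these values. The set of active values depends only on $z_1,\ldots,z_{i-1}$. If $i$ is used then $z_i$ is active, so $i$ is used with probability at most $2\E[a_i]/\lambda$.

For each active $c$, choose $u_c \in K_{i,c}$ and $w_c \in W_{i-1} \cap V_{i,c}$ with $\ip{u_c}{w_c} \neq 0$. The vector $u_c$ is orthogonal to $V_{i,c'}$ for every $c' \neq c$. Hence the pairs $(u_c,w_c)$ form a biorthogonal system, and $u_c$ is orthogonal to $W_i$ whenever $c \neq z_i$. It follows that the vectors $w_c \in W_{i-1}$ with $c \neq z_i$ are linearly independent modulo $W_i$, so
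\[ \dim W_{i-1}-\dim W_i \geq a_i-1. \]
Summing over $i$ gives $\sum_i a_i \leq r+N$. The expected number of used coordinates is thus at most $2(r+N)/\lambda \leq 0.03k$, and we apply Markov's inequality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:core}]
By Claim~\ref{claim:stable} and a union bound, with probability at least $0.99$ we have $\rho_A=\rho'_A$ for all small $A$. With probability at least $0.94$, the conclusions of Claims~\ref{claim:split} and~\ref{claim:cost} hold as well. We show that in this case $z$ is not extendable.

Suppose that it is, and take $w \in W(T,z) \setminus V(\Gamma(z))$. There is a vector $u \in V(\Gamma(z))^\perp$ with $\ip{u}{w} \neq 0$. The set $\Gamma(z)$ contains all the points that agree with $z$ nowhere, so $u \in K(z)$. We may therefore write $u=\sum_i u_i$ with $u_i \in K_{i,z_i}$. Define
\[ x_i=\ip{u_i}{w} \qquad (i \in [N]). \]
Then $\sum_i x_i=\ip{u}{w} \neq 0$. Also, $x_i \neq 0$ only if $i$ is used, so $\wt(x)<k$.

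Let $A \in \calA$, and put $u_A=\sum_{i \in A}u_i \in K_A$. Consider an index $j$ with $y^j \in T \cap Q'_A(z)$. We have $\ip{u}{v_j}=0$ because $y^j \in \Gamma(z)$. For $i \notin A$ we have $\ip{u_i}{v_j}=0$ because $y^j_i \neq z_i$. So $u_A$ is orthogonal to $V(T \cap Q'_A(z))$. Since $\rho_A=\rho'_A$, it is also orthogonal to $V(T \cap Q_A(z))$, which contains $w$. Thus $\sum_{i \in A}x_i=\ip{u_A}{w}=0$.

We have found a solution of $\calA$ of weight smaller than $k$, a contradiction.
\end{proof}

To apply Lemma~\ref{lemma:core} to all sketches at once, we count their possible behaviors.

\begin{lemma}\label{lemma:count}
Fix $y^1,\ldots,y^m \in \Omega$ and a box $T$. As $v_1,\ldots,v_m$ range over $\F^r$, the set of extendable points takes at most $2^{m^3}$ values.
\end{lemma}

\begin{proof}
Let $L=N^3+1$, and let $M$ be the $r \times m$ matrix with columns $v_j$. Let $\Phi$ be the $(L-1)r \times Lm$ matrix of the map
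\[ (c^1,\ldots,c^L) \mapsto (Mc^1-Mc^2,\ldots,Mc^1-Mc^L), \qquad c^1,\ldots,c^L \in \F^m. \]
Given $B_1,\ldots,B_L \subseteq \Omega$, keep in the $l$th block of columns of $\Phi$ only the columns $j$ with $y^j \in B_l$. The resulting matrix has rank $\sum_l \dim V(B_l)-\dim \bigcap_l V(B_l)$. Taking $B_2=\cdots=B_L=\emptyset$, we see that the zero-pattern of the minors of $\Phi$ determines $\dim V(B)$ for every $B$. It therefore determines the dimension of every intersection of at most $L$ spaces of this form. In particular, it determines whether $\dim W(T,z)>\dim (W(T,z) \cap V(\Gamma(z)))$, and hence which points are extendable.

There are at most $2^{2Lm}$ minors, and they are polynomials of degree at most $Lr$ in the $rm$ entries of $M$. By Theorem~\ref{thm:RBG} and $3Lr \leq m$, the number of zero-patterns is at most $(2^{2Lm}Lr+1)^{rm} \leq 2^{3Lrm^2} \leq 2^{m^3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
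It remains to prove Item~\ref{itm:no}. Consider a set $I \subseteq [n]$ of size $m$, vectors $v_b \in \F^r$ for $b \in I$, and a box $T$. Let $X \subseteq T$ be the set of points that are extendable with respect to the sketch $(z^b,v_b)_{b \in I}$ and the box $T$. Call the sample $z^1,\ldots,z^n$ {\em typical} if for all such choices,
\begin{equation}\label{eq:typical}
\frac{|\{a \in [n] \setminus I \mid z^a \in X\}|}{n-m} \leq \frac{|X|}{|\Omega|}+0.1.
\end{equation}
Fix $I$ and condition on the points $z^b$ with $b \in I$. By Lemma~\ref{lemma:count}, there are at most $2^{N\lambda} \cdot 2^{m^3}$ possible sets $X$. The other $n-m$ points are independent and uniform, so by Hoeffding's inequality each such set violates~\eqref{eq:typical} with probability at most $e^{-(n-m)/50}$. Since $n=m^4$ and $m \geq 10^{16}$, the sample fails to be typical with probability at most
\[ n^m \cdot 2^{N\lambda} \cdot 2^{m^3} \cdot e^{-(n-m)/50} \leq 2^{3m^3} \cdot e^{-m^4/100}<1/2. \]

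Fix a typical sample, and suppose that $G$ has an $r$-dimensional representation $(u_a,v_a)_{a \in [n]}$. Choose a uniformly random set $J \subseteq [n]$ of size $m+1$, a uniformly random $a \in J$, and, independently, a random box $T$. Let $I=J \setminus \{a\}$, and use the sketch $(z^b,v_b)_{b \in I}$. Given $I$ and $T$, the vertex $a$ is uniform in $[n] \setminus I$. By~\eqref{eq:typical} and Lemma~\ref{lemma:core},
\begin{equation}\label{eq:upper}
\Pr[z^a \mbox{ is extendable}] \leq \E\big[|X|/|T|\big]+0.1 \leq 0.2.
\end{equation}

We now bound the same probability from below. First, $\Pr[z^a \notin T] \leq N\ell/\lambda=0.01$. Next, condition on $J$ and $T$. For a fixed set $B \subseteq \Omega$, at most $r$ vertices $a \in J$ satisfy
\[ z^a \in B \qquad \mbox{and} \qquad v_a \notin \mathrm{span}\{v_b \mid b \in J \setminus \{a\},~z^b \in B\}, \]
because the vectors $v_a$ of these vertices are linearly independent. There are at most $N^3\lambda^3$ sets $B$ of the form $T \cap Q_A(z)$ with $A$ small. Hence the probability that $z^a \in T$ and $v_a \notin W(T,z^a)$ is at most $rN^3\lambda^3/m \leq 0.01$.

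So with probability at least $0.98$, we have $z^a \in T$ and $v_a \in W(T,z^a)$. The vector $u_a$ is orthogonal to $V(\Gamma(z^a))$, since the vertices $b \in I$ with $z^b \in \Gamma(z^a)$ are not adjacent to $a$. As $\ip{u_a}{v_a} \neq 0$, we get $v_a \notin V(\Gamma(z^a))$. Thus $z^a$ is extendable with probability at least $0.98$, contradicting~\eqref{eq:upper}. Every typical sample therefore gives $\minrk_\F(G)>r=\lambda k/100$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We first extend the reduction to general linear systems.

\begin{proposition}\label{prop:general}
There is a randomized polynomial-time algorithm that, given a system $Hx=b$ with integer coefficients and positive integers $k,g$, all in unary, outputs a graph $G$ and an integer $\kappa$ such that the following holds for every field $\F$.
\begin{enumerate}
  \item If the system has a solution over $\F$ of weight at most $k$, then always $\minrk_\F(G) \leq \kappa$.
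  \item If it has no solution over $\F$ of weight at most $gk$, then with probability at least $1/2$ we have $\minrk_\F(G)>g\kappa/200$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $x_1,\ldots,x_D$ be the unknowns. By adding unknowns that appear in no equation, we may assume that $D \geq gk$. We build a check system, starting with the variables $x_0,x_1,\ldots,x_D$.

A new variable $y'$ with the check $\{y,y'\}$ is forced to equal $-y$. A new variable $y''$ with the check $\{y,y',y''\}$ is forced to equal $-(y+y')$. These two operations let us copy, negate, and add variables. We use them in three stages.
\begin{enumerate}
  \item For each nontrivial equation, compute the corresponding entry of $Hx-x_0b$ into a new variable, and force it to be zero by a check of size one. Let $D'$ be the number of variables at the end of this stage.
  \item For each $j \in [D]$, add $D'$ new variables equal to $-x_j$.
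  \item For each variable $y \neq x_0$ created so far, including $x_1,\ldots,x_D$, add a new variable equal to $-y$.
\end{enumerate}
The number of variables is $N=2D'(D+1)-1 \geq 2D'gk$. The assignments that satisfy all the checks correspond to the pairs $(x_0,x)$ with $Hx=x_0b$. In such an assignment the sum of all the variables is $x_0$, by the third stage, and the weight lies between $2D'\wt(x)$ and $2D'(\wt(x)+1)$.

In the first case of the proposition, the check system thus has a solution of weight at most $4D'k$. In the second case it has no solution of weight smaller than $2D'gk$, as otherwise $x/x_0$ would solve $Hx=b$ with weight smaller than $gk$. Apply Theorem~\ref{thm:reduction} and set $\kappa=4\lambda D'k$.
\end{proof}

Next we need a polynomial gap for sparse solutions. As noted in the introduction, the following result and its construction are due, for $p=2$, to~\cite{OpenAI26}.

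\begin{proposition}\label{prop:sparse}
Fix a prime $p$. Given a 3CNF formula $\varphi$ and a positive integer $g$, one can construct in time polynomial in $|\varphi|$ and $g$ a linear system over $\F_p$ and a positive integer $k$ with the following properties. If $\varphi$ is satisfiable then the system has a solution of weight at most $k$. Otherwise it has no solution of weight at most $gk$.
\end{proposition}

\begin{proof}
Suppose that $\varphi$ has $s$ variables and $M$ clauses, each on three distinct variables. Set
\[ h=2g(M+1), \qquad \tau=sh^2+1, \qquad J=\tau+8h. \]
Let $\K$ be the smallest field of characteristic $p$ whose size $q$ exceeds $2(h+1)sJ$. Fix distinct elements $a_1,\ldots,a_s \in \K$, and let $k=(M+1)q$.

\medskip\noindent{\em The system.}
A {\em table} is a function $\xi:\K \times \K \to \F_p$. It is {\em regular} if for each $0 \leq j \leq J$ there is a polynomial $\mu_j \in \K[X]$ of degree at most $sj$ such that
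\[ \sum_{w \in \K}\xi(a,w)w^j=\mu_j(a) \qquad \mbox{for all } a \in \K, \]
where $0^0=1$. The polynomials $\mu_j$ are unique and depend linearly on $\xi$. Let $\Lambda_\xi$ be the $\K(X)$-linear functional on the polynomials in $Y$ of degree at most $J$ defined by $\Lambda_\xi(Y^j)=\mu_j$. For $b \in \{0,1\}$, we say that $\xi$ {\em respects} $(i,b)$ if $(X-a_i)^j$ divides $\Lambda_\xi((Y-b)^j)$ for all $j \leq J$.

The unknowns are the entries of a main table $\xi_0$, and of a table $\xi_{C,\beta}$ for every clause $C$ and each of the seven assignments $\beta$ to its variables that satisfy it. We require that:
\begin{itemize}
  \item all the tables are regular, and $\sum_w \xi_0(a,w)=1$ for all $a \in \K$;
  \item $\sum_\beta \xi_{C,\beta}=\xi_0$ for every clause $C$;
  \item $\xi_{C,\beta}$ respects $(i,\beta_i)$ for every variable $i$ of $C$.
\end{itemize}
Using interpolation and a basis of $\K$ over $\F_p$, these conditions can be written in polynomial time as linear equations over $\F_p$.

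\medskip\noindent{\em Completeness.}
Given a satisfying assignment $\sigma$, let $f \in \K[X]$ have degree less than $s$ and satisfy $f(a_i)=\sigma_i$ for all $i$. Let $\xi_0$ be the indicator of the pairs $(a,f(a))$. Let $\xi_{C,\beta}=\xi_0$ if $\beta$ agrees with $\sigma$, and let it be zero otherwise. Since $\Lambda_{\xi_0}((Y-b)^j)=(f-b)^j$, this is a solution, and its weight is $k$.

\medskip\noindent{\em Soundness.}
Consider a solution of weight at most $gk=hq/2$, and let $\xi$ be any one of its tables. For more than $q/2$ points $a$, the function $\xi(a,\cdot)$ has at most $h$ nonzero values. Let $d \leq h$ be the largest number of nonzero values at one of these points.

At each of these points, the matrix $(\mu_{e+e'})_{0 \leq e \leq d,\,0 \leq e' \leq J-d}$ evaluates to a sum of at most $d$ matrices of rank one. Its minors of order $d+1$ have degree at most $(h+1)sJ<q/2$, so they vanish identically. At a point with exactly $d$ nonzero values, the submatrix $(\mu_{e+e'})_{0 \leq e,e'<d}$ evaluates to $ZDZ^T$, with $Z$ a Vandermonde matrix on distinct nodes and $D$ an invertible diagonal matrix. So this submatrix is nonsingular over $\K(X)$, and the last row of the large matrix is a combination of the others. In other words:
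\begin{enumerate}
  \item[(i)] the form $(R,R') \mapsto \Lambda_\xi(RR')$ is nondegenerate on the polynomials in $Y$ of degree less than $d$;
  \item[(ii)] there is a monic $P_\xi \in \K(X)[Y]$ of degree $d$ such that $\Lambda_\xi$ vanishes on all its multiples of degree at most $J$.
\end{enumerate}

For the main table we have $\mu_0=1$, so $P_{\xi_0}$ is not constant. Fix a root $\alpha$ of it in an algebraic closure of $\K(X)$. For each $i$, extend the order of vanishing at $a_i$ to a valuation $\ord_i$ of this closure. Set $\sigma_i=1$ if $\ord_i(\alpha-1)>0$, and $\sigma_i=0$ otherwise. Then $\ord_i(\alpha-b)>0$ implies $\sigma_i=b$ for both $b \in \{0,1\}$. We show that $\sigma$ satisfies every clause $C$.

The polynomial $P=\prod_\beta P_{\xi_{C,\beta}}$ has degree at most $7h$. By (ii), $\Lambda_{\xi_0}(PY^e)=\sum_\beta \Lambda_{\xi_{C,\beta}}(PY^e)=0$ for all $e<h$. By (ii) for $\xi_0$, the same holds with $P$ replaced by its remainder modulo $P_{\xi_0}$, and by (i) this remainder is zero. Hence $\alpha$ is a root of $P_\xi$ for some $\xi=\xi_{C,\beta}$. Let $d \geq 1$ be the degree of $P_\xi$.

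Let $i$ be a variable of $C$, and put $S=(Y-\beta_i)/(X-a_i)$. As $\xi$ respects $(i,\beta_i)$, each $\nu_j=\Lambda_\xi(S^j)$ with $j \leq J$ is a polynomial in $X$ of degree at most $sj$. Consider the matrices
\[ B=(\nu_{e+e'})_{0 \leq e,e'<d} \qquad \mbox{and} \qquad B'=(\nu_{\tau+e+e'})_{0 \leq e,e'<d}. \]
By (i), $\det B$ is a nonzero polynomial, and its degree is at most $sh^2$. Let $L$ be the matrix over $\K(X)$ defined by $S^{\tau+e} \equiv \sum_{e'<d}L_{e,e'}S^{e'} \pmod{P_\xi}$ for $0 \leq e<d$. Multiplying by powers of $S$ and using (ii) gives $B'=LB$. Hence $(\det B) \cdot L$ has entries in $\K[X]$.

Substituting $Y=\alpha$ in the definition of $L$ shows that $\theta^\tau$ is an eigenvalue of $L$, where $\theta=(\alpha-\beta_i)/(X-a_i)$. So $(\det B) \cdot \theta^\tau$ is integral over $\K[X]$, and
\[ \tau \cdot \ord_i(\theta) \geq -\ord_i(\det B) \geq -sh^2>-\tau. \]
Thus $\ord_i(\alpha-\beta_i)=\ord_i(\theta)+1>0$, and $\sigma_i=\beta_i$. This holds for all three variables of $C$, so $\sigma$ satisfies $C$.
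\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given a 3CNF formula $\varphi$, apply Proposition~\ref{prop:sparse} with $g=|\varphi|$, and view the coefficients as integers between $0$ and $p-1$. Solutions over $\F$ are no sparser than solutions over $\F_p$. Indeed, an $\F_p$-linear map $\F \to \F_p$ that fixes $1$, applied to each entry, sends solutions to solutions without increasing the weight.

Now apply Proposition~\ref{prop:general}. The resulting graph has $n \leq |\varphi|^{O(1)}$ vertices, so there is $c=c(p)>0$ such that $n^c \leq g/200$ for all sufficiently large formulas. Run the supposed approximation algorithm, and accept if its output is at most $g\kappa/200$. Satisfiable formulas are always accepted, and unsatisfiable ones are rejected with probability at least $1/2$. Hence $\mathsf{NP} \subseteq \mathsf{coRP}$, which implies $\mathsf{NP}=\mathsf{ZPP}$.
\end{proof}

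\subsection{Proof of Theorem~\ref{thm:zero}}

Here we replace Proposition~\ref{prop:sparse} with the standard reduction from label cover (see~\cite{ABSS97}).

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
Apply Theorem~\ref{thm:LC} to a formula $\varphi$ with $t=\lceil (\log |\varphi|)^{1/\epsilon} \rceil$. Take an unknown $x_{u,a}$ for each vertex $u \in U \cup U'$ and each of its labels $a$, and impose the equations
\[ \sum_{b \in \Sigma'}x_{u',b}=1 \quad (u' \in U'), \qquad \sum_{a \in \pi_e^{-1}(b)}x_{u,a}=x_{u',b} \quad (e=(u,u'),~b \in \Sigma'). \]
A labeling that satisfies all the edges gives a solution of weight at most $k=2|U|$.

Conversely, take any solution over $\F$. Give each $u' \in U'$ a label $b$ with $x_{u',b} \neq 0$. Give each $u \in U$ a uniformly random label among the $s_u$ labels $a$ with $x_{u,a} \neq 0$. By the equations, $s_u \geq 1$ and every edge at $u$ is satisfied with probability at least $1/s_u$. By convexity, the expected fraction of satisfied edges is at least $|U|/\sum_{u \in U} s_u$. So if $\varphi$ is unsatisfiable, every solution has weight at least $2^{\gamma t}|U|>gk$, where $g=\lfloor 2^{\gamma t}/3 \rfloor$.

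Proposition~\ref{prop:general} now gives, in quasi-polynomial time, a graph on $n$ vertices with $\log n=O(t\log|\varphi|)=O(t^{1+\epsilon})$. For large formulas we thus have $2^{(\log n)^{1-\epsilon}} \leq g/200$, and we conclude as in the proof of Theorem~\ref{thm:main}.
\end{proof}

\subsection{Consequences for Related Problems}\label{sec:consequences}

In embedded index coding~\cite{PW19} there is no server, and the clients broadcast functions of the bits that they hold. The orthogonality dimension of the complement of $G$ over $\F$ is the least dimension of a representation of $G$ in which $u_a=v_a$ for every vertex $a$.

\begin{corollary}
Unless $\mathsf{NP}=\mathsf{ZPP}$, for each of the following quantities there is $c>0$ such that it cannot be approximated in polynomial time on $n$-vertex graphs to within a factor of $n^c$:
\begin{enumerate}
  \item the length of an optimal linear index code over $\F_2$;
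  \item the length of an optimal linear embedded index code over $\F_2$;
  \item the orthogonality dimension over any fixed finite field.
\end{enumerate}
\end{corollary}

\begin{proof}
The first quantity is the minrank over $\F_2$~\cite{BBJK11}. For graphs without isolated vertices, the second lies between the minrank and twice the minrank~\cite{PW19}. Isolated vertices can be removed in advance, as each of them adds exactly one to the minrank.

The third quantity, taken for the complement of $G$, is at least $\minrk_\F(G)$. Every element of a finite field is a sum of two squares. Writing each $x_i$ in this way in the proof of Claim~\ref{claim:yes} gives a representation with $u_a=v_a$ in twice the dimension. So the gap in the proof of Theorem~\ref{thm:main} shrinks by a factor of at most $2$.
\end{proof}

\section{Concluding Remarks}\label{sec:remarks}

\begin{itemize}
  \item The exponent in Theorem~\ref{thm:main} is small, and we have not tried to optimize it. We do not know whether the factor $n^{1-\epsilon}$ is hard. Our graphs cannot show this, since even in the satisfiable case they have minrank of order at least $\lambda$, which exceeds the gap. It is also open whether the reduction can be derandomized, and whether a polynomial factor is hard over the reals.
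  \item A linear index code for messages of $b$ symbols gives a scalar linear code of the same total length, by setting all but one symbol of each message to zero. A polynomial gap therefore persists for vector linear codes whose block length is a small enough power of $n$. Our proof says nothing about unbounded block lengths or about non-linear codes. It would be interesting to prove a similar hardness result for the broadcast rate.
\end{itemize}

\end{document}
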